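\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bth}{\boldsymbol{\theta}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Density of Lee-Yang zeros]{Loewner flow of Lee-Yang zeros and their density near the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Lee-Yang zeros of Ising ferromagnets with a transitive symmetry group. We
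prove that raising the interactions moves the zeros by a Loewner flow: the normalized
free energy changes by composition with a holomorphic self-map of the right half-plane.
In particular, the Binder cumulant is monotonic in the temperature. Our main application
is the predicted scaling form of the density of zeros. In any dimension, if the free
energy in real fields has a near-critical scaling limit, then so do the zeros, and
their limit has a density apart from a possible atom at the Yang-Lee edge. On $\ZZ^2$ we
prove unconditionally, on both sides of the critical temperature, that the rescaled zeros
converge to an absolutely continuous measure.
\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Overview}
By the theorem of Lee and Yang \cite{LY52}, the partition function of an Ising ferromagnet
can vanish only at imaginary external fields $ix$. The program they proposed is to read the
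phase transition off the density $g_\beta(x)$ of these zeros in the thermodynamic limit.
Near the critical inverse temperature $\beta_c$, this density is predicted to have a scaling
form \cite{IPZ83}, which on $\ZZ^2$ reads
\begin{equation}\label{eq:pred}
g_\beta(x)\approx|\beta-\beta_c|^{1/8}\,g_\pm\bigl(x/|\beta-\beta_c|^{15/8}\bigr),
\qquad\pm=\text{ the sign of }\beta-\beta_c.
\end{equation}
The function $g_-$ is the basic object in the dispersion relations of Fonseca and
Zamolodchikov \cite{FZ03}, and the Yang-Lee edge singularity is its behavior at the end of
its support.

That zeros have a density at all is not automatic: on the Cayley tree their limiting
distribution is singular \cite{CHJR19}. A density has been obtained on $\ZZ^d$ at very low
temperature \cite{BBCKK04}, on the diamond hierarchical lattice \cite{BLR17}, and on the
complete graph \cite{Kab22}. Near $\beta_c$ on $\ZZ^d$, the published results known to us
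concern the first zero \cite{JN24,BCS26} or the model at $\beta=\beta_c$
\cite{CGN14,CGN16}. They give no regularity for the distribution of zeros beyond the edge.

Hou, Jiang and Newman \cite{HJN23}, following Nishimori and Griffiths \cite{NG83}, approached
this program through the motion of the zeros. They treated one varying interaction on a
general graph, and all interactions at once on the complete graph. On general graphs, the
first zero and the Ursell functions are monotonic in the interactions \cite{CJN23}. Here we
find a law of motion for all the zeros that holds on every vertex-transitive graph
(Theorem \ref{thm:flow}). It says that the image of the right half-plane under the free
energy shrinks as the temperature falls. In a scaling limit, a change of temperature only
dilates this image. The image, or its complement, is therefore starlike, and this forces the
zeros to have a density (Theorem \ref{thm:scal}). On $\ZZ^2$ we obtain \eqref{eq:pred} in
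integrated form (Theorem~\ref{thm:Z2}).

\subsection{Main results}
Let $V$ be a set of $n$ vertices, and let $\bJ=(J_{uv})$ be nonnegative interactions indexed by
unordered pairs of distinct vertices. For $\bh\in\mathbb{C}^V$, put
\begin{equation}
Z_{\bJ}(\bh):=\sum_{\sigma\in\{-1,+1\}^V}\exp\Bigl[\sum_{uv}J_{uv}\sigma_u\sigma_v+\sum_uh_u\sigma_u\Bigr].
\end{equation}
We write $Z_\bJ(z)$ if all $h_u$ equal $z$, and $\langle\cdot\rangle_\bJ$ for the zero-field
expectation. Let $\HH:=\{z:\Re z>0\}$. Let $\nu_\bJ$ give mass $1/n$ to each positive zero $x_j$ of
$x\mapsto Z_\bJ(ix)$, counted with multiplicity. By the Hadamard factorization (see Lemma 1
of \cite{HJN23}), the \textit{normalized free energy} is
\begin{equation}\label{eq:F}
F_\bJ(z):=\frac1n\log\frac{Z_\bJ(z)}{Z_\bJ(0)}=\int\log\Bigl(1+\frac{z^2}{x^2}\Bigr)\nu_\bJ(dx),\qquad z\in\HH.
\end{equation}
Our first result describes the motion of the zeros.

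\begin{theorem}\label{thm:flow}
Let $\bJ\leq\bJ'$ both be invariant under a group that acts transitively on $V$. Then there is
a holomorphic map $\omega:\HH\to\HH$ such that
\begin{equation}\label{eq:sub}
F_{\bJ'}=F_\bJ\circ\omega.
\end{equation}
Suppose also that the pairs with $J_{uv}>0$ form a connected graph. For $t\in[0,1]$, let
$Z_t:=Z_{\bJ+t(\bJ'-\bJ)}$, and let $0=s_0(t)<\dots<s_{n-1}(t)$ be the critical points of
$x\mapsto Z_t(ix)$ in $[0,\pi)$. Then
\begin{enumerate}[a)]
\item each critical value $|Z_t(is_k(t))|/Z_t(0)$ is nondecreasing in $t$;
\item there are $r_k(t)\geq0$ such that every zero $x_j(t)$ satisfies
\begin{equation}\label{eq:ode}
x_j'(t)=\sum_{k=0}^{n-1}r_k(t)\cot\bigl(x_j(t)-s_k(t)\bigr).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:binder}
Let $\bJ\leq\bJ'$ be as in \eqref{eq:sub} and $M:=\sum_u\sigma_u$. For every real $y$,
\begin{equation}\label{eq:mgf}
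\Bigl\langle\exp\Bigl[yM/\langle M^2\rangle_{\bJ'}^{1/2}\Bigr]\Bigr\rangle_{\bJ'}\leq
\Bigl\langle\exp\Bigl[yM/\langle M^2\rangle_{\bJ}^{1/2}\Bigr]\Bigr\rangle_{\bJ}.
\end{equation}
In particular, on any finite vertex-transitive graph, such as a torus, the Binder cumulant
$1-\langle M^4\rangle/(3\langle M^2\rangle^2)$ of \cite{Bin81} is nondecreasing in $\beta$.
\end{corollary}

We now turn to $\ZZ^d$, with interactions $\beta J_{uv}$, where $J\geq0$ is translation
invariant and summable. Let $F_\beta$ and $\nu_\beta$ be the limits of $F_\bJ$ and $\nu_\bJ$ along
tori of growing size (see Lemma \ref{lem:lim}). Thus $F_\beta(h)$ is the pressure at field
$h$ minus the pressure at zero field, and $\nu_\beta$ is the limiting distribution of zeros.

\begin{theorem}\label{thm:scal}
Let $d\geq1$ and $\beta_c<\infty$, and let $\beta$ tend to $\beta_c$ from one side. Suppose that
there are positive functions $a(\beta)$ and $b(\beta)$, with $a$ continuous and $a(\beta)\to0$,
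such that
\begin{equation}\label{eq:widom}
F_\beta\bigl(b(\beta)\xi\bigr)/a(\beta)\to\Phi(\xi)\in[0,\infty)\quad\text{for all }\xi>0,\qquad\Phi\not\equiv0.
\end{equation}
Then there is a measure $\nu$ on $(0,\infty)$ such that
$\nu_\beta((0,b(\beta)\xi])/a(\beta)\to\nu((0,\xi])$ whenever $\nu(\{\xi\})=0$. If $\nu\neq0$ and
$\xi_0$ is the infimum of its support, then $\nu$ is absolutely continuous on $(\xi_0,\infty)$.
On each compact subset of this interval, its density is in $L^q$ for some $q>1$. In the case
$\beta\downarrow\beta_c$, one has $\xi_0=0$.
\end{theorem}

\begin{remark}
Assumption \eqref{eq:widom} is Widom's scaling hypothesis \cite{Wid65}. It involves only real
fields. It does not require $a$ and $b$ to be powers of $|\beta-\beta_c|$, so logarithmic
corrections are allowed.
\end{remark}

Our main result verifies \eqref{eq:widom} in two dimensions and excludes an atom at $\xi_0$.

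\begin{theorem}\label{thm:Z2}
For the nearest-neighbor Ising model on $\ZZ^2$, there are locally integrable functions
$g_+,g_-\geq0$ on $[0,\infty)$, each with nonzero integral, such that for every $\xi>0$,
\begin{equation}
\lim_{\beta\to\beta_c\pm0}\frac{\nu_\beta\bigl((0,|\beta-\beta_c|^{15/8}\xi]\bigr)}{|\beta-\beta_c|^2}=\int_0^\xi g_\pm(x)\,dx.
\end{equation}
\end{theorem}

\begin{remark}
Theorems \ref{thm:scal} and \ref{thm:Z2} concern the scaling limit. We do not prove that
$\nu_\beta$ itself has a density at a fixed $\beta$, and we do not determine the edge exponent.
For $d\geq3$ we do not verify \eqref{eq:widom}. Theorem \ref{thm:flow} gives monotonicity of the
critical values between the zeros, not of the individual zeros.
\end{remark}

Section \ref{sec:flow} derives a Loewner equation for $F_\bJ$ from a comparison inequality for
complex fields, and proves Theorem \ref{thm:flow}. The passage from a Loewner equation to
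subordination is classical \cite{Pom75}; on the complete graph, the analogous dynamics appears
in \cite{Kab22}. Section \ref{sec:ac} proves Theorem \ref{thm:scal}, using ideas from the theory
of functions starlike with respect to a boundary point \cite{Rob81}. Section \ref{sec:Z2}
proves Theorem \ref{thm:Z2}. There, an atom at the edge is ruled out because zeros have integer
multiplicities, whereas the limiting field is invariant under continuous translations. We use
the Griffiths, FKG and GHS inequalities freely.

\section{Motion with respect to all interactions}\label{sec:flow}
We use the Lee-Yang theorem in its multivariate form: $Z_\bJ(\bh)\neq0$ if $\Re h_u>0$ for all
$u$. It implies that $\Re\partial_u\log Z_\bJ(\bh)\geq0$ on the same set, where
$\partial_u:=\partial/\partial h_u$. For $\bh,\bth\in\RR^V$, let
$\varphi_\bh(\bth):=Z_\bJ(\bh+i\bth)/Z_\bJ(\bh)$.

The following inequality is a complex-field relative of that of Ding, Song and Sun
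\cite{DSS23}, and shares with their proof an induction on the number of vertices; see also the
maximum principles in \cite{ABBD26,Ho26}. We need it only as a tool and claim no priority for it.

\begin{proposition}\label{prop:comp}
For any $\bJ\geq0$, if $|h'_u|\leq h_u$ for all $u$, then $|\varphi_{\bh'}(\bth)|\leq|\varphi_\bh(\bth)|$.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. By continuity we may assume that all
$J_{uv}>0$. We drop $\bJ$ from the notation and write $m_w(\bh):=\partial_w\log Z(\bh)$. By FKG and
spin-flip symmetry,
\begin{equation}\label{eq:fkg}
|m_w(\bh')|\leq m_w(\bh),\qquad m_w(\bh)\geq\tanh h_w.
\end{equation}
Let a hat refer to the model on $V\setminus\{w\}$, and let $\bJ_w:=(J_{uw})_{u\neq w}$. Conditioning
on $\sigma_w$ gives
\[
\varphi_{\bh'}(\bth)=\sum_\pm\frac{1\pm m_w(\bh')}{2}\,e^{\pm i\theta_w}\,\hat\varphi_{\bh'\pm\bJ_w}(\bth).
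\]
The number $\gamma:=|\hat\varphi_{\bh+\bJ_w}(\bth)|$ is positive by the Lee-Yang theorem. By the
induction hypothesis, $|\hat\varphi_{\bh'\pm\bJ_w}(\bth)|\leq\gamma$, also for $\bh'=\bh$. Hence
$|\varphi_{\bh'}(\bth)|\leq\gamma$ and $|\varphi_\bh(\bth)|\geq m_w(\bh)\gamma$. So the ratio
$R:=|\varphi_{\bh'}(\bth)|/|\varphi_\bh(\bth)|$ is continuous for $\bh\neq0$, and
\begin{equation}\label{eq:coth}
R\leq\coth h_w\quad\text{whenever }h_w>0.
\end{equation}

\begin{claim}\label{clm:corner}
If $\bh\to0$ and $\bth\to\bth^*$, then $\limsup R\leq1$.
\end{claim}
\begin{proof}
This is clear if $Z(i\bth^*)\neq0$, so suppose that $Z(i\bth^*)=0$. Let $P_u(\bth)$ be the part of the
sum $Z(i\bth)$ with $\sigma_u=+1$. It is nonzero by the Lee-Yang theorem on $V\setminus\{u\}$. We have
$Z(i\bth)=2\Re P_u$ and $\partial_uZ(i\bth)=ia_u(\bth)$, where $a_u:=2\Im P_u$. Therefore
$a_u(\bth^*)\neq0$ for all $u$.

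These numbers have the same sign. Otherwise some $\mathbf{k}\in(0,\infty)^V$ would satisfy
$\sum_uk_ua_u(\bth^*)=0$. The implicit function theorem would then give zeros of $Z$ of the form
$i\bth^*+\epsilon\mathbf{k}+O(\epsilon^2)$, contrary to the Lee-Yang theorem.

Put $X:=Z(i\bth)+i\sum_uh_ua_u(\bth)$, and define $X'$ in the same way from $\bh'$. For $\bth$ near
$\bth^*$ we have $|X'|\leq|X|$ and $|X|\geq c|\bh|$. The claim follows, since
$Z(\bh+i\bth)=X+O(|\bh|^2)$, $Z(\bh'+i\bth)=X'+O(|\bh|^2)$ and $Z(\bh)/Z(\bh')\to1$.
\end{proof}

Suppose that $\sup R>1$. By \eqref{eq:coth}, Claim \ref{clm:corner} and periodicity in $\bth$, the
supremum is attained at some $(\bh,\bh',\bth)$ with $\bh\neq0$. Choose $w$ with $h_w>0$, and
$\epsilon\in\{-1,+1\}$ with $\epsilon h_w'=|h'_w|$. Put
\[
\mu:=m_w(\bh),\quad\mu':=m_w(\bh'),\quad c:=m_w(\bh+i\bth)-\mu,\quad c':=m_w(\bh'+i\bth)-\mu'.
\]
Replacing $(h_w,h'_w)$ by $(h_w+s,h'_w+\epsilon s)$ multiplies $R$ by
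\begin{equation}\label{eq:slide}
\Bigl|1+\frac{\epsilon c'\tanh s}{1+\epsilon\mu'\tanh s}\Bigr|\Big/\Bigl|1+\frac{c\tanh s}{1+\mu\tanh s}\Bigr|.
\end{equation}
This replacement respects the constraint $|h_w'|\leq h_w$ for all $s\geq0$ and for small negative
$s$. Maximality thus gives $\Re(\epsilon c')=\Re c$. Raising $h_w$ alone gives $\Re c\geq0$, and
varying $\theta_w$ gives $\Im c'=\Im c$. Since $\epsilon\mu'\leq\mu$ by \eqref{eq:fkg}, the factor
\eqref{eq:slide} is at least $1$ for all $s\geq0$. Letting $s\to\infty$ contradicts \eqref{eq:coth}.
\end{proof}

We apply the proposition at points where two magnetizations vanish. Write
$e_{uv}(z):=\partial_u\partial_vZ_\bJ(z)/Z_\bJ(z)$ for the two-point function in the constant field $z$.

\begin{lemma}\label{lem:crit}
Let $s\in\RR$ and $u\neq v$. If $Z_\bJ(is)\neq0$ and $\partial_uZ_\bJ(is)=\partial_vZ_\bJ(is)=0$, then
$e_{uv}(is)\geq e_{uv}(0)$.
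\end{lemma}
\begin{proof}
Let $A$ and $B$ be the parts of the sum $Z_\bJ(is)$ with $(\sigma_u,\sigma_v)=(+,+)$ and $(+,-)$. Let
$A_0$ and $B_0$ be the same parts of $Z_\bJ(0)$. The other two parts of $Z_\bJ(is)$ are $\bar A$ and
$\bar B$. The assumption says that $\Im(A+B)=\Im(A-B)=0$, so $A$ and $B$ are real. Apply
Proposition \ref{prop:comp} on $V\setminus\{u,v\}$, with $\bh=\bJ_u+\bJ_v$ and $\bh'=\bJ_u-\bJ_v$.
It gives $|B|/B_0\leq|A|/A_0$. Also $B_0<A_0$ or $B_0=A_0$, by Griffiths' inequality, and $A+B\neq0$.
So $-1<B/A\leq B_0/A_0$, and
\[
e_{uv}(is)=\frac{1-B/A}{1+B/A}\geq\frac{1-B_0/A_0}{1+B_0/A_0}=e_{uv}(0).\qedhere
\]
\end{proof}

We next record how free energies pass to limits. By the Herglotz representation, a holomorphic
function $f$ on $\HH$ with $\Re f\geq0$ that is real on $(0,\infty)$ has the form
\begin{equation}\label{eq:herg}
f(z)=2cz+\int_{[0,\infty)}\frac{2z}{z^2+x^2}\,\mu(dx),\qquad c\geq0,\ \mu\geq0.
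\end{equation}
Let $\cL$ be the class of functions $F\not\equiv0$ on $\HH$ that are convex on $(0,\infty)$ and have
the form
\[
F(z)=cz^2+\int_{(0,\infty)}\log(1+z^2/x^2)\,\nu(dx),\qquad c\geq0,\ \nu\geq0.
\]
If $F\in\cL$, then $\Re F'>0$ on the convex set $\HH$, so $F$ is injective. It also maps $(0,\infty)$
increasingly onto itself. For $F,G\in\cL$, write $G\prec F$ if $G(\HH)\subseteq F(\HH)$. In that
case $\omega:=F^{-1}\circ G$ is a holomorphic self-map of $\HH$ that preserves $(0,\infty)$, so it
has the form \eqref{eq:herg}.

\begin{lemma}\label{lem:lim}
Let $F_k\in\cL$ have measures $\nu_k$, and converge pointwise on $(0,\infty)$ to a finite function
$F\not\equiv0$. Then $F$ extends to a member of $\cL$, with measure $\nu$ say. The convergence is
locally uniform on $\HH$, and $\nu_k((0,\xi])\to\nu((0,\xi])$ whenever $\nu(\{\xi\})=0$. If
$G_k\to G$ in the same sense and $G_k\prec F_k$, then $G\prec F$.
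\end{lemma}
\begin{proof}
By convexity, $F_k'(1)\leq F_k(2)$. Since $\Re F_k'>0$, the $F_k'$ form a normal family. Every
limit has the form \eqref{eq:herg} and equals $F'$ on $(0,\infty)$. So $F_k'$ converges locally
uniformly, and $\nu_k$ converges vaguely on $[0,\infty)$. The limit $F$ is convex and
$0\leq F(\xi)\leq\xi F(1)$ for $\xi\leq1$. Hence the limit measure has no atom at $0$, and
$F\in\cL$ by integration.

Finally, let $\omega_k:=F_k^{-1}\circ G_k$. Then $\omega_k(1)\to F^{-1}(G(1))\in(0,\infty)$. So a
subsequence of $\omega_k$ converges to a self-map $\omega$ of $\HH$, and $G=F\circ\omega$.
\end{proof}

We can now derive the Loewner equation.

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Adding $\epsilon$ to all interactions and using Lemma \ref{lem:lim}, we may assume connectedness
also for \eqref{eq:sub}. The zeros of $Z_t$ are then simple \cite{NG83} (see Proposition 1 of
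\cite{HJN23}). Let $F_t$ be the corresponding free energy and $m:=\partial_zF_t$. By \eqref{eq:F},
$m'(ix)>0$ for real $x$ away from the zeros of $Z_t(ix)$. So there is exactly one critical point
between consecutive zeros, and it is a simple zero of $m$. Direct differentiation gives
\begin{equation}\label{eq:loewner}
\partial_tF_t(z)=p_t(z)\,\partial_zF_t(z),\qquad
p_t(z):=\frac{1}{n\,m(z)}\sum_{uv}(J'_{uv}-J_{uv})\bigl(e_{uv}(z)-e_{uv}(0)\bigr).
\end{equation}

The function $p_t$ is rational in $w=e^{-2z}$. It is holomorphic for $|w|<1$, because $\Re m>0$ on
$\HH$ and $m=1$ at $w=0$. It is also holomorphic at the zeros of $Z_t$, because they are simple.
On the circle $|w|=1$ it is purely imaginary, and its only possible poles are simple ones at
$z=is_k$.

By transitivity, $\partial_u\log Z_t(z)=m(z)$ for every $u$. Hence Lemma \ref{lem:crit} applies to
every pair $u,v$ at $s=s_k$, and the residue $r_k$ of $p_t$ at $is_k$ is nonnegative. The difference
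$p_t(z)-\sum_kr_k\coth(z-is_k)$ is holomorphic for $|w|\leq1$, imaginary on the circle, and real at
$w=0$. It therefore vanishes:
\begin{equation}\label{eq:p}
p_t(z)=\sum_{k=0}^{n-1}r_k(t)\coth\bigl(z-is_k(t)\bigr).
\end{equation}

Differentiating $Z_t(ix_j(t))=0$ gives $ix_j'=-p_t(ix_j)$, which is \eqref{eq:ode}. The logarithmic
derivative in $t$ of the $k$-th critical value is
$\sum_{uv}(J'_{uv}-J_{uv})(e_{uv}(is_k)-e_{uv}(0))\geq0$, which proves a).

By \eqref{eq:p}, $\Re p_t\geq0$ on $\HH$. Moreover $p_t$ is bounded on each half-plane
$\{\Re z\geq\epsilon\}$, uniformly in $t$, since $\sum_kr_k=p_t(+\infty)$ is bounded. So for $z\in\HH$
the solution of $\zeta'(t)=p_{1-t}(\zeta(t))$ with $\zeta(0)=z$ exists in $\HH$ for $t\in[0,1]$. By
\eqref{eq:loewner}, $F_{1-t}(\zeta(t))$ is constant. Thus $F_1(z)=F_0(\zeta(1))$, and $F_1\prec F_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:binder}]
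By \eqref{eq:herg}, $\omega(z)/z$ is nonincreasing on $(0,\infty)$. Since
$F_\bJ(z)\sim\langle M^2\rangle_\bJ z^2/(2n)$, its limit at $0$ is
$\kappa:=(\langle M^2\rangle_{\bJ'}/\langle M^2\rangle_\bJ)^{1/2}$. Hence
$F_{\bJ'}(z)\leq F_\bJ(\kappa z)$ for $z>0$, which gives \eqref{eq:mgf}. The last statement follows by
comparing the terms of order $y^4$.
\end{proof}

\section{Absolute continuity of scaling limits}\label{sec:ac}
This section contains the proof of Theorem \ref{thm:scal}. Its analytic part is the following.

\begin{proposition}\label{prop:star}
Let $\Phi\in\cL$ have measure $\nu\neq0$, and let $\xi_0$ be the infimum of the support of $\nu$.
Suppose that either
\begin{enumerate}[a)]
\item $s\Phi\prec\Phi$ for all $s\in(0,1)$, or
\item $s\Phi\prec\Phi$ for all $s>1$.
\end{enumerate}
Then on each compact interval $K\subset(\xi_0,\infty)$, the measure $\nu$ has a density in $L^q(K)$
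for some $q>1$. In case b), $\xi_0=0$.
\end{proposition}
\begin{proof}
Let $Q:=\{re^{i\vartheta}:r>0,\ 0<\vartheta<\pi/2\}$. By the definition of $\cL$, both $\Phi(z)$ and
$z\Phi'(z)$ have positive imaginary part on $Q$. Denote their arguments by $A(z),B(z)\in(0,\pi)$.

The map $\omega_s:=\Phi^{-1}(s\Phi)$ has the form \eqref{eq:herg}, so $\Im(\omega_s(z)/z)\leq0$ on
$Q$. As $s\to1$,
\[
\frac{\omega_s(z)}{z}=1+(s-1)\frac{\Phi(z)}{z\Phi'(z)}+o(|s-1|).
\]
Hence $\Im(\Phi/(z\Phi'))$ is nonnegative on $Q$ in case a), and nonpositive in case b). Since
$r\partial_rA=\Im(z\Phi'/\Phi)$, we conclude that on $Q$,
\begin{equation}\label{eq:args}
B\leq A\text{ and }\partial_rA\leq0\ \text{ in case a)},\qquad
B\geq A\text{ and }\partial_rA\geq0\ \text{ in case b)}.
\end{equation}

By Fatou's theorem, for almost every $r_1>0$ the function $\Phi(r_1e^{i\vartheta})$ has a finite
limit as $\vartheta\uparrow\pi/2$. Its imaginary part is $\pi\nu((0,r_1])$. Fix such an
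$r_1\in(\xi_0,\min K)$. Then for some $\kappa>0$,
\begin{equation}\label{eq:arc}
\kappa\leq A(r_1e^{i\vartheta})\leq\pi-\kappa,\qquad\vartheta\in[\pi/4,\pi/2).
\end{equation}
Let $D:=\{re^{i\vartheta}:r>r_1,\ \pi/4<\vartheta<\pi/2\}$. By \eqref{eq:args} and \eqref{eq:arc}, on
$D$ we have $B\in(0,\pi-\kappa]$ in case a), and $B\in[\kappa,\pi)$ in case b). In both cases there is
a constant $\gamma$ with $|B-\gamma|\leq(\pi-\kappa)/2$ on $D$. For $1<q<\pi/(\pi-\kappa)$, it follows that
\[
|z\Phi'(z)|^q\leq C\Re\bigl[(e^{-i\gamma}z\Phi'(z))^q\bigr],\qquad z\in D.
\]
The right side is a positive harmonic function on $D$. Its integrals over the segments
$\epsilon+iK$ therefore stay bounded as $\epsilon\downarrow0$, by the Poisson representation in a
half-disc. So $\Phi'(\epsilon+i\,\cdot)$ is bounded in $L^q(K)$. The measures
$\pi^{-1}\Re\Phi'(\epsilon+i\xi)\,d\xi$ converge vaguely to $\nu$ on $(0,\infty)$. Applied to a
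slightly larger interval, this shows that $\nu$ has a density in $L^q(K)$.

Finally, suppose that $\xi_0>0$ in case b). For $r<\xi_0$, the function $\Phi$ extends to $ir$ with a
negative value, so $A(re^{i\vartheta})\to\pi$ as $\vartheta\uparrow\pi/2$. As $\partial_rA\geq0$, this
contradicts \eqref{eq:arc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scal}]
Tori with periodized interactions are transitive, and their pressures converge for real fields.
By Theorem \ref{thm:flow} and Lemma \ref{lem:lim}, $F_\beta\in\cL$ and
\begin{equation}\label{eq:Zd}
F_{\beta_2}\prec F_{\beta_1}\quad\text{whenever }\beta_1\leq\beta_2.
\end{equation}
Put $\Phi_\beta(z):=F_\beta(b(\beta)z)/a(\beta)$. Lemma \ref{lem:lim} shows that $\Phi\in\cL$ and that
the rescaled measures converge. Note that $\Phi_\beta(\HH)=F_\beta(\HH)/a(\beta)$ does not depend on $b$.

Fix $s\in(0,1)$. Since $a$ is continuous and tends to $0$, for each $\beta$ there is $\beta'$ strictly
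between $\beta$ and $\beta_c$ with $a(\beta')=sa(\beta)$. By \eqref{eq:Zd},
$s\Phi_{\beta'}\prec\Phi_\beta$ if $\beta<\beta_c$, and $s^{-1}\Phi_\beta\prec\Phi_{\beta'}$ if
$\beta>\beta_c$. Let $\beta\to\beta_c$. Lemma \ref{lem:lim} gives $s\Phi\prec\Phi$ in the first case and
$s^{-1}\Phi\prec\Phi$ in the second. Proposition \ref{prop:star} now applies.
\end{proof}

\section{The planar model}\label{sec:Z2}
It remains to prove Theorem \ref{thm:Z2}. Let $\eta:=|\beta-\beta_c|$ be small, and let
$\langle\cdot\rangle$ be the zero-field plus state on $\ZZ^2$. We use two known facts.
\begin{enumerate}[(P1)]
\item As $\beta\to\beta_c$ from either side, the functions
$\eta^{-k/8}\langle\sigma_{\lfloor x_1/\eta\rfloor}\cdots\sigma_{\lfloor x_k/\eta\rfloor}\rangle$ converge
almost everywhere on $(\RR^2)^k$, for each $k$. The limits are translation invariant, and the limit
for $k=2$ is not zero. This is the theorem of Palmer and Tracy \cite{PT81}; see also \cite{Pal07}.
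\item $0\leq\langle\sigma_0;\sigma_x\rangle\leq C(1+|x|)^{-1/4}e^{-c\eta|x|}$, and
$\langle\sigma_0\rangle\asymp\eta^{1/8}$ for $\beta>\beta_c$.
\end{enumerate}
The magnetization in (P2) and the correlation length $\asymp1/\eta$ are part of the exact solution
\cite{MW73}. For $|x|\leq C/\eta$, the two-point bound follows from the critical one-arm estimate
\cite{DHN11} and its stability below the correlation length \cite[Theorems 1.3 and 1.4]{DM22}. It
extends along an axis by log-convexity (reflection positivity), and then to all $x$ by \cite{MMS77}.

For a bounded, piecewise continuous $f:\RR^2\to\mathbb{C}$ with compact support, let
\[
X_\beta(f):=\eta^{15/8}\sum_{x\in\ZZ^2}f(\eta x)\sigma_x.
\]
The Gaussian inequality \cite{New75} bounds a correlation by a sum of products of one- and
two-point functions. With (P2), it provides a locally integrable majorant in (P1). So all moments
of $X_\beta(f)$ converge. By the Griffiths and GHS inequalities and (P2),
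$\langle e^{X_\beta(zf)}\rangle$ is bounded locally uniformly in $z\in\mathbb{C}$. Hence
$\cZ(f):=\lim\langle e^{X_\beta(f)}\rangle$ exists on each side of $\beta_c$. The convergence is locally
uniform, and $\cZ$ is entire, on each finite-dimensional space of such functions $f$.

\begin{lemma}\label{lem:widom}
Assumption \eqref{eq:widom} holds on both sides of $\beta_c$, with $a=\eta^2$ and $b=\eta^{15/8}$. The
limit is $\Phi(\xi)=\lim|S|^{-1}\log\cZ(\xi1_S)$, taken along squares $S\uparrow\RR^2$, and its measure
$\nu$ is not zero.
\end{lemma}
\begin{proof}
Let $\Lambda\subset\ZZ^2$ be finite, $x\in\Lambda$ and $h>0$. By the FKG and GHS inequalities, extending the
field $h$ from $\Lambda$ to all of $\ZZ^2$ raises the magnetization at $x$ by an amount between $0$ and
$h\sum_{y\notin\Lambda}\langle\sigma_x;\sigma_y\rangle$. Summing over $x$ and integrating in $h$, we get
\[
0\leq|\Lambda|F_\beta(h)-\log\bigl\langle e^{h\sum_{x\in\Lambda}\sigma_x}\bigr\rangle\leq
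\frac{h^2}{2}\sum_{x\in\Lambda,\,y\notin\Lambda}\langle\sigma_x;\sigma_y\rangle.
\]
Take $h=\eta^{15/8}\xi$ and $\Lambda=\eta^{-1}S\cap\ZZ^2$, where $S$ has side $L\geq1$. By (P2), the right
side is at most $C\xi^2L$. So every limit point of $F_\beta(\eta^{15/8}\xi)/\eta^2$ exceeds
$L^{-2}\log\cZ(\xi1_S)$ by an amount in $[0,C\xi^2/L]$. Letting $L\to\infty$ proves the convergence, and
$\Phi\not\equiv0$ by (P1).

If $\nu$ were zero, $\Phi$ would be a positive multiple of $\xi^2$. For $\beta>\beta_c$, this contradicts
the bound $\Phi(\xi)\geq c\xi$ given by (P2). For $\beta<\beta_c$, it contradicts
$F_\beta(h)\leq F_{\beta_c}(h)\leq Ch^{16/15}$, which holds by \cite{CGN14}.
\end{proof}

From now on we consider only the limit $\beta\uparrow\beta_c$, and $k$ is always a positive even
integer. The scaled Ursell functions converge to locally integrable, symmetric, translation invariant
functions $u_k$. By Shlosman's inequalities \cite{Shl86} (see also \cite{CJN23}),
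$U_k:=(-1)^{k/2-1}u_k/(k-1)!\geq0$. For small $f$,
\begin{equation}\label{eq:Psi}
\Psi(f):=-\log\cZ(if)=\sum_k\frac1k\int U_k(x_1,\dots,x_k)f(x_1)\cdots f(x_k)\,dx_1\cdots dx_k.
\end{equation}
Let $t_k:=\int U_k(0,x_2,\dots,x_k)\,dx_2\cdots dx_k$.

\begin{lemma}\label{lem:tk}
All $t_k$ are finite, and $t_k=2\int x^{-k}\,\nu(dx)$ for $k\geq4$.
\end{lemma}
\begin{proof}
By (P2), $t_2<\infty$. Let $C_1,\dots,C_k$ be unit squares of the integer grid whose union has large
diameter $R$. They split into two nonempty families with unions $E$ and $E'$ at distance at least
$R/k-3$. Choose $\theta>0$, depending only on $k$, so that $\theta^2\iint_{(E\cup E')^2}U_2\leq1$.

Let $T$ be one of $E$, $E'$ and $E\cup E'$. Since $\cos y\geq1-y^2/2$, we have $\cZ(i\theta'1_T)\geq1/2$
for $|\theta'|\leq\theta$. The zeros of $z\mapsto\cZ(iz1_T)$ are real, by the theorems of Lee-Yang and
Hurwitz. So \eqref{eq:Psi} converges at $f=\theta1_T$. Newman's inequality \cite{New80} states that
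$|\mathbb{E}e^{i(X+Y)}-\mathbb{E}e^{iX}\mathbb{E}e^{iY}|\leq\operatorname{Cov}(X,Y)$ for positively
associated $X,Y$. Together with $U_k\geq0$ and (P2), it gives
\[
\frac{\theta^k}{k}\int_{C_1\times\dots\times C_k}U_k\leq\Psi(\theta1_{E\cup E'})-\Psi(\theta1_E)-\Psi(\theta1_{E'})
\leq2\theta^2\iint_{E\times E'}U_2\leq C_k'e^{-cR/k}.
\]
Summing over the squares shows that $t_k<\infty$.

For a square $S$, the function $|S|^{-1}\log\cZ(z1_S)$ is in $\cL$ by Lemma \ref{lem:lim}. Call its measure
$\nu_S$. Comparing Taylor coefficients gives $2\int x^{-k}d\nu_S\leq|S|^{-1}\int_{S^k}U_k\leq t_k$, and
the first inequality is an equality for $k\geq4$. As $S\uparrow\RR^2$, the middle term tends to $t_k$, and
$\nu_S\to\nu$ vaguely by Lemmas \ref{lem:lim} and \ref{lem:widom}. For $k\geq4$, the bounds at orders $2$
and $k+2$ make $x^{-k}$ uniformly integrable, and the identity follows.
\end{proof}

\begin{proposition}\label{prop:atom}
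The measure $\nu$ has no atom at $\xi_0$.
\end{proposition}
\begin{proof}
Suppose that $\alpha:=\nu(\{\xi_0\})>0$; then $\xi_0>0$. After multiplying $X_\beta$ by a constant, we may
assume that $\xi_0=1$. By Lemma \ref{lem:tk}, the $t_k$ are positive and tend to $2\alpha$. Hence
\eqref{eq:Psi} converges, and $\cZ(if)\neq0$, for every test function with $\|f\|_\infty<1$.

Let $g:\RR^2\to[0,1]$ be Lipschitz, compactly supported and not zero. For any measurable $f$ with
$\|f\|_\infty<1$, define
\[
M_g(f):=\sum_k\int U_k(x_1,\dots,x_k)\,g(x_1)f(x_2)\cdots f(x_k)\,dx_1\cdots dx_k.
\]
Then $|M_g(f)|\leq C/(1-\|f\|_\infty)$, and $M_g(f1_S)\to M_g(f)$ as $S\uparrow\RR^2$. If $f$ is a test
function, then $M_g(f)$ is the derivative of $\Psi(f+\epsilon g)$ at $\epsilon=0$.

Call a holomorphic function $N$ on $\{\Im\zeta>0\}$ with $\Im N\leq0$ an \textit{anti-Pick function}. It
has a Nevanlinna representation, in which a measure on $\RR$ is integrated against the kernel
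$1/(\zeta-x)+x/(1+x^2)$. If anti-Pick functions converge on an open subset of the half-plane, then
they converge on all of it, and their measures converge vaguely.

Let $f_0$ and $w\geq0$ be real test functions with $\|f_0-\zeta w\|_\infty<1$ for some real $\zeta$. For
$\Im\zeta>0$, the field $i(f_0-\zeta w)$ has nonnegative real part. We approximate $\cZ$ by finite
systems with a small extra positive field, and use the two forms of the Lee-Yang theorem stated in
Section~\ref{sec:flow}, together with Hurwitz's theorem. This shows that $\cZ(i(f_0-\zeta w))\neq0$ for
$\Im\zeta\neq0$, and that
\begin{equation}\label{eq:pick}
\zeta\mapsto M_g(f_0-\zeta w)\text{ extends to an anti-Pick function.}
\end{equation}

\begin{claim}\label{clm:a}
For $s\in[0,1]$, the limit $H(s):=\lim_{\delta\downarrow0}\delta M_g\bigl(1-\delta(1+sg)\bigr)$ exists. For a
suitable choice of $g$, we have $H(1)<H(0)$.
\end{claim}
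\begin{proof}
Apply \eqref{eq:pick} with $f_0=1_S$ and $w=(1+sg)1_S$, and let $S\uparrow\RR^2$. We find that
$\zeta\mapsto M_g(1-\zeta(1+sg))$ extends to an anti-Pick function. It is real and analytic on $(0,1)$, so
its measure does not charge that interval. Thus $H(s)$ exists and equals the mass of this measure at $0$.
In particular, for $0<\epsilon<1/2$,
\begin{equation}\label{eq:mass}
H(1)\leq2\epsilon\,\bigl|\Im M_g\bigl(1-\epsilon(1+i)(1+g)\bigr)\bigr|.
\end{equation}

Let $M(r):=\sum_kt_kr^{k-1}$. Since $t_k\to2\alpha$, we have $\zeta M(1-\zeta)\to\alpha$ as $\zeta\to0$
with $|\arg\zeta|\leq\pi/4$. Now take $g=g_0(\cdot/L)$ for a fixed admissible $g_0$. Then
$H(0)=\alpha L^2\int g_0$. By dominated convergence, as $L\to\infty$, the right side of \eqref{eq:mass}
divided by $L^2$ tends to
\[
2\epsilon\,\Bigl|\Im\int g_0(y)\,M\bigl(1-\epsilon(1+i)(1+g_0(y))\bigr)dy\Bigr|.
\]
As $\epsilon\downarrow0$, this tends to $\alpha\int g_0/(1+g_0)$, which is less than $\alpha\int g_0$. It
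suffices to choose $\epsilon$ small and then $L$ large.
\end{proof}

We fix such a $g$, and describe $H$ in two incompatible ways. The first uses translation invariance.

\begin{claim}\label{clm:cont}
There is a finite measure $\lambda$ on $[0,1]$, whose support contains an interval $[0,u_*]$ with $u_*>0$,
such that $H(s)=\int(1+su)^{-1}\lambda(du)$ for $s\in[0,1]$.
\end{claim}
\begin{proof}
Under $\mathbb{E}_k$, let $x_1=0$ and let $(x_2,\dots,x_k)$ have density $U_k(0,\cdot)/t_k$. Put
\[
\psi(y):=\frac1k\sum_{j=1}^kg(x_j+y),\qquad
\lambda_k(I):=\mathbb{E}_k\int_{\RR^2}\psi(y)\,1_{\{\psi(y)\in I\}}\,dy.
\]
Each $\lambda_k$ is a measure on $[0,1]$ of total mass $\int g$. By the symmetry and translation
invariance of $U_k$,
\[
M_g(f)=\sum_kt_k\,\mathbb{E}_k\int_{\RR^2}\frac1k\sum_{j=1}^kg(x_j+y)\prod_{l\neq j}f(x_l+y)\,dy.
\]
For $f=1-\delta(1+sg)$ with $\delta\leq1/4$, the product differs from $e^{-\delta k(1+s\psi(y))}$ by at most
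$C(\delta+k\delta^2)e^{-\delta k}$. These errors have a bounded sum over $k$. Therefore
\[
\delta N(\delta)\to H(s)\ \text{ as }\delta\downarrow0,\qquad\text{where }\
N(\delta):=\sum_kt_k\int e^{-\delta k(1+su)}\lambda_k(du).
\]
It follows that $(\log K)^{-1}\int_{1/K}^1N(\delta)\,d\delta\to H(s)$ as $K\to\infty$. We integrate term by
term, and use that $\sum_kk^{-1}|e^{-ck/K}-1_{\{k\leq K\}}|$ is bounded uniformly in $K\geq1$ and
$c\in[1,2]$. This yields
\[
H(s)=\lim_{K\to\infty}\int\frac{\bar\lambda_K(du)}{1+su},\qquad
\bar\lambda_K:=\frac{1}{\log K}\sum_{k\leq K}\frac{t_k}{k}\lambda_k.
\]
The $\bar\lambda_K$ have bounded mass. Let $\lambda$ be a weak limit point. Since $H(1)<H(0)$, there is
$u_*>0$ with $\lambda((u_*,1])>0$.

Fix $0<u_1<u_2<u_*$. The function $\psi$ has compact support, and its Lipschitz constant is at most that of
$g$. Suppose that $\psi$ exceeds $u_*$ somewhere. Then it takes the value $(u_1+u_2)/2$, and so it lies in
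$[u_1,u_2]$ on a disc whose radius depends only on $u_1$, $u_2$ and $g$. Since $\int\psi=\int g$, we obtain
$\lambda_k([u_1,u_2])\geq c\,\lambda_k((u_*,1])$, with $c>0$ independent of $k$. This inequality passes to
$\lambda$, because $[u_1,u_2]$ is closed and $(u_*,1]$ is open in $[0,1]$. Hence $\lambda([u_1,u_2])>0$.
\end{proof}

By Claim \ref{clm:cont}, $H$ extends to an anti-Pick function. Its measure is the image of
$u^{-1}\lambda(du)$, restricted to $(0,1]$, under $u\mapsto-1/u$. The support of this measure contains the
half-line $(-\infty,-1/u_*]$.

The second description uses the zeros. Let $\delta$ be small, and let the square $S$ contain the support of
$g$. The function
\[
H_{\delta,S}(s):=\delta M_g\bigl((1-\delta)1_S-\delta sg\bigr)
\]
is anti-Pick by \eqref{eq:pick}. It is the logarithmic derivative of the entire function
$s\mapsto\cZ(i(1-\delta)1_S-i\delta sg)$. Its measure thus counts the zeros of that function, and is integer
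valued. The $H_{\delta,S}$ are uniformly bounded on the disc $|s-1/2|<1$. They converge to $H$ on $[0,1]$ as
$S\uparrow\RR^2$ and then $\delta\downarrow0$, so by Vitali's theorem they converge on the disc. Hence the
measure of $H$ is a locally finite vague limit of integer valued measures, and its support is discrete. This
is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z2}]
By Lemma \ref{lem:widom} and Theorem \ref{thm:scal}, on each side of $\beta_c$ the rescaled zeros converge to
a measure $\nu\neq0$ on $(0,\infty)$ that is absolutely continuous on $(\xi_0,\infty)$. For
$\beta\downarrow\beta_c$ we have $\xi_0=0$. For $\beta\uparrow\beta_c$, Proposition \ref{prop:atom} gives
$\nu((0,\xi_0])=0$. In both cases $\nu$ is absolutely continuous. In particular it has no atoms, so the
convergence holds at every $\xi$.
\end{proof}

\end{document}
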